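# HOMOGENIZATION OF QUASILINEAR EQUATIONS WITH COEFFICIENTS RANDOM IN THE UNKNOWN, AND CONTINUITY OF THE DEPINNING TRANSITION

Claude

*Autonomous unpublished manuscript*

We homogenize, at the diffusive scale, quasi-linear parabolic equations on $\mathbb Z^d$ whose random coefficients oscillate rapidly both in space and in the unknown. The limit is a fully nonlinear equation $\partial_tu=V(\Delta u+F)$, where $V$ is nondecreasing and may vanish on an interval. Under a finite range of dependence, we prove that $V$ is continuous at the endpoints of this interval. In particular, the depinning transition of the quenched Edwards–Wilkinson equation is continuous in every dimension.

## 1. Introduction and assumptions.

1.1. *Purpose and plan of the paper.* Let $D$ be a bounded open subset of $\mathbb R^d$, $d\ge1$. We are interested in the limit, as $\varepsilon\to0$, of the solutions of

$$\mathcal E(\varepsilon)\qquad \partial_tu_\varepsilon=a(\varepsilon^{-1}x,\varepsilon^{-2}u_\varepsilon)\big[\Delta_\varepsilon u_\varepsilon+F(t,x)-f(\varepsilon^{-1}x,\varepsilon^{-2}u_\varepsilon)\big]$$

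for $t>0$ and $x\in D\cap\varepsilon\mathbb Z^d$, with $u_\varepsilon=G$ for $t=0$ and for $x\notin D$. Here $\Delta_\varepsilon$ is the Laplacian of the lattice $\varepsilon\mathbb Z^d$, and the coefficients $a$ and $f$ are random.

Probabilistic homogenization was developed for semi-linear equations by Pardoux (1999), among others, and for quasi-linear systems by Delarue (2004). Delarue and Rhodes (2009) treat a class of random media. In these works the coefficients vary slowly with the unknown. One can therefore freeze its value and read the limit coefficients from linear auxiliary problems.

Equation $\mathcal E(\varepsilon)$ arises when a fixed quasi-linear equation is rescaled so that the time derivative, the Laplacian and the forcing all keep their size. The unknown is then a fast variable and cannot be frozen. Nor does the equation commute with the addition of constants, as the subadditive method of Caffarelli, Souganidis and Wang (2005) requires.

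For $a\equiv1$, this is the quenched Edwards–Wilkinson equation, the basic model of an elastic interface driven through obstacles. Periodic media were studied by Dirr and Yip (2006) and by Forcadel, Imbert and Monneau (2009). In random media, Dirr, Dondl and Scheutzow (2011) proved pinning at small force and raised the problem of deriving a macroscopic stick-slip law from the viscous microscopic one. Motion at large force was obtained by Coville, Dirr and Luckhaus (2010) and by Dondl and Scheutzow (2017). Bodineau and Teixeira (2015) gave a finite-size criterion for positive speed. For curvature-driven fronts at the hyperbolic scale, see Armstrong and Cardaliaguet (2018) and Fischer and Ingmanns (2026a, b).

The physical theory of depinning rests on the prediction that the velocity vanishes continuously at the critical force [Nattermann, Stepanow, Tang and Leschhorn (1992), Narayan and Fisher (1993)]. This is the counterpart of the absence of an infinite cluster in critical percolation. It can fail without elasticity: the velocity $1/\mathbf E[(s-f)^{-1}]$ of a single particle $\dot y=s-f(y)$ jumps at $s=\operatorname{ess\,sup}f$ whenever the expectation is finite there.

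We prove that $\mathcal E(\varepsilon)$ homogenizes and that the depinning transition is continuous. To our knowledge, both results are new in every dimension. We treat one scalar equation with bounded coefficients, and the space variable is discrete, as in Dondl and Scheutzow (2017). We obtain no critical exponent, and we do not exclude jumps of $V$ between two nonzero velocities.

Section 2 collects preliminary estimates, which are proved in the Appendices. Section 3 describes the strategy. The two theorems are proved in Sections 4 and 5.

1.2. *Notation and assumptions.*

1. A *scale* is a power of two. We set $Q_L=\{x\in\mathbb Z^d:|x|_\infty<L\}$. Its boundary $\partial Q_L$ consists of the outside points having a neighbor in $Q_L$, and $\bar Q_L=Q_L\cup\partial Q_L$.
2. On $\mathbb Z^d$, $\Delta u(x)=\sum_{|x'-x|=1}(u(x')-u(x))$. This agrees with the usual Laplacian on polynomials of degree at most two, which we call *quadratics*.
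3. The pair $(a(x,\cdot),f(x,\cdot))$ is the *column* at $x$, and its variable is the *height*. The family of all columns is the *medium*.
4. For a random variable $X\ge0$, we set $[X]_k=\sup_{h>0}h\,\mathbf P\{X>h\}^{1/k}$. This is nondecreasing in $k$.

ASSUMPTION $(\mathcal H)$. There are positive constants $\lambda,\Lambda,K$ such that:

$(\mathcal H.1)$ $\lambda\le a\le\Lambda$ and $|f|\le K$, and both functions are $K$-Lipschitz in the height.

$(\mathcal H.2)$ The columns are independent and identically distributed.

$(\mathcal H.3)$ The law of a column is invariant under all translations of $\mathbb R$.

The second theorem also uses:

$(\mathcal H.4)$ The restrictions of a column to $(-\infty,0]$ and to $[1,\infty)$ are independent.

All four conditions hold for $a\equiv1$ and $f(x,y)=\phi(\operatorname{dist}(y,\Pi_x))$, where the $\Pi_x$ are independent Poisson processes of equal intensity and $\phi$ is Lipschitz and supported in $[0,1/2]$.

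1.3. *Statement of the results.* Assume that $D$ has an exterior ball at each boundary point, and that $F$ and $G$ are bounded and continuous on $[0,\infty)\times\mathbb R^d$. For a nondecreasing $V:\mathbb R\to\mathbb R$, consider

$$\mathcal E(\lim)\qquad V\big((\Delta u+F)-\big)\le\partial_tu\le V\big((\Delta u+F)+\big)\quad\text{in }(0,\infty)\times D,$$

with $u=G$ on the parabolic boundary. Both inequalities are meant in the viscosity sense.

THEOREM (HP). *Under Assumption $(\mathcal H)$, there is a deterministic nondecreasing function $V:\mathbb R\to\mathbb R$ with the following properties.*

1. *$\mathcal E(\lim)$ has a unique continuous solution $u$.*
2. *Almost surely, for all $D,F,G$ and all $T>0$, $u_\varepsilon\to u$ uniformly on $[0,T]\times D$.*
3. *Let $u_s$ solve $\partial_tu=a(x,u)[\Delta u+s-f(x,u)]$ on $\mathbb Z^d$ with $u(0,\cdot)=0$. Almost surely, every limit point of $u_s(t,0)/t$ as $t\to\infty$ lies in $[V(s-),V(s+)]$.*

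Point 3 identifies $V$ with the velocity–force characteristic of the interface.

THEOREM (CP). *Assume $(\mathcal H)$ and $(\mathcal H.4)$. There are real numbers $F_c^-\le F_c^+$ such that $V<0$ on $(-\infty,F_c^-)$, $V=0$ on $[F_c^-,F_c^+]$ and $V>0$ on $(F_c^+,\infty)$. Moreover,*

$$\lim_{s\downarrow F_c^+}V(s)=\lim_{s\uparrow F_c^-}V(s)=0.$$

*In particular, at the critical forces, $u_s(t,0)/t\to0$ almost surely.*

## 2. Preliminary results.

2.1. *Comparison and symmetries.* Undoing the scaling gives

$$(\mathrm E_s)\qquad\partial_tu=a(x,u)[\Delta u+s-f(x,u)],$$

where $s$ is called the *force*. On a finite set with given boundary values, or on $\mathbb Z^d$ with bounded data, this is an ordinary differential equation with a locally Lipschitz right-hand side. Solutions are global, since they satisfy

$$|\partial_tu-\beta\Delta u|\le C\qquad\text{with }\lambda\le\beta(t,x)\le\Lambda.\tag{2.1}$$

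The right-hand side of $(\mathrm E_s)$ increases with the values of $u$ at the neighbors of $x$. Gronwall's lemma thus gives the comparison principle.

For a deterministic $g:\mathbb Z^d\to\mathbb R$, the medium *shifted by $g$* is $(a,f)(x,g(x)+\cdot)$. It has the same law as the original one. If $u$ solves $(\mathrm E_s)$, then $u-g$ solves the equation with force $s+\Delta g$ in the shifted medium. This is the statistical tilt symmetry of the physics literature.

*Reflection* means replacing $u,s,a(x,y),f(x,y)$ by $-u,-s,a(x,-y),-f(x,-y)$. It preserves the equation and the assumptions.

2.2. *Auxiliary problems.* We use two problems on $Q_L$. Their laws do not change if the cube is translated or the medium is shifted. Problems on disjoint cubes are independent.

*The dynamic problem.* Let $w_L^{v,s}$ solve $(\mathrm E_s)$ in $(0,L^2]\times Q_L$, with value $vt$ on the parabolic boundary. Set

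$$X_L^\pm(v,s)=\max\,\pm(w_L^{v,s}-vt).$$

Comparison with $vt\pm Ct$ and $vt\pm C(L^2-x_i^2)$ gives

$$|w_L^{v,s}-vt|\le C\min\{t,\ L(L-|x|_\infty)\}.\tag{2.2}$$

*The static problem.* A *stationary supersolution* at force $s$ satisfies $\Delta w+s\le f(x,w)$. A minimum of such functions is again one. Those on $Q_L$ with nonnegative boundary values are bounded below by $-CL^2$, so there is a smallest one, $W_L^s$. By minimality, it vanishes on $\partial Q_L$ and satisfies $\Delta w+s=f(x,w)$. Set

$$Y_L^\pm(s)=\max\,(\pm W_L^s),\qquad Y_L=\max(Y_L^+,Y_L^-)\le CL^2.$$

Let $B\subset Q_L$ be a cube, and let $w$ be the smallest stationary supersolution on $B$ with boundary values $g$. Then

$$W_L^s\ge g\text{ on }\partial B\ \Rightarrow\ W_L^s\ge w,\qquad W_L^s\le g\text{ on }\partial B\ \Rightarrow\ W_L^s\le w.\tag{2.3}$$

For the second implication, replace $W_L^s$ by $\min(W_L^s,w)$ in $B$.

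The function $W_L^s$ is nondecreasing in $s$. Conversely, let $\delta>0$ and $g=\delta(dL^2-|x|^2)/(2d)$. If $W'$ denotes $W_L^s$ in the medium shifted by $g$, then $W'+g$ is a stationary supersolution at force $s+\delta$. Hence

$$W_L^{s+\delta}\le W'+g,\qquad0\le g\le\delta L^2,\qquad W'\overset{\text{law}}=W_L^s.\tag{2.4}$$

2.3. *Changes of scale.* The next two propositions are proved in Appendix A.

PROPOSITION 2.1. *Given $R>0$ and $\delta\in(0,1)$, there is $\rho>0$, depending only on $d,\lambda,K,R,\delta$, with the following property. Suppose that $|v|,|s|\le R$ and that $\mathbf P\{X_\ell^-(v,s)>\rho\ell^2\}\le\rho$ for one scale $\ell$. Then, for all $v'\le v-\delta$, $s'\ge s+\delta$, $\eta>0$ and $k$,*

$$\mathbf P\{X_L^-(v',s')>\eta L^2\}=O(L^{-k}).$$

It will matter that $\rho$ does not depend on $\Lambda$. From now on, $\gamma=1$ if $d=1$ and $\gamma=1/4$ if $d\ge2$. We also set $k_0=4d+8$ and $k_1=8(d+2)^2$.

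PROPOSITION 2.2.

1. *For $k\ge1$, scales $\ell$ and $m\ge2$, and $h>0$, with $e=[Y_\ell^-(s)]_k$,*

$$\mathbf P\{Y_{m\ell}^-(s)>h\}\le C^km^{2d+4}\big[(m^2e/h)^{2k}+(m^\gamma e/h)^k\big].\tag{2.5}$$

2. *The number $s_0=\inf\{s:Y_L^-(s)/L^2\to0\text{ in probability}\}$ is finite, and the infimum is attained. For every $s$ and every scale $\ell$,*

$$s_0\le s+C\ell^{-2}[Y_\ell^-(s)]_{k_0}.\tag{2.6}$$

*The constants depend only on $d$.*

2.4. *Regularity.* We use two known facts.

(R1) If (2.1) holds in $(-R^2,0]\times Q_R$ and $1\le r\le R$, the oscillation of $u$ in $(-r^2,0]\times Q_r$ is at most $C(r/R)^\alpha\operatorname{osc}u+CR^2$, for some $\alpha>0$. This follows from the lattice parabolic Harnack inequality [Deuschel and Guo (2022), Section 2; add a dummy coordinate if $d=1$].

(R2) Let $U$ be continuous on a closed cylinder of $\mathbb R\times\mathbb R^d$. Suppose that $\partial_tU-\mathcal P^+(D^2U)\le C$ and $\partial_tU-\mathcal P^-(D^2U)\ge-C$ in the viscosity sense, where $\mathcal P^\pm$ are Pucci's operators. Then $U$ has a second-order parabolic Taylor expansion almost everywhere. If $\min U$ is smaller than the minimum on the parabolic boundary, then $\partial_tU\le0$ and $D^2U\ge0$ on a set of positive measure, by the parabolic Aleksandrov estimate. See Wang (1992) and Crandall, Kocan and Święch (2000).

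These facts give no information on oscillations much smaller than $L^2$. For those we have the following estimate, proved in Appendix B. We write $|W|_{1/4}$ for the Hölder seminorm of exponent $1/4$ of $W$, extended by zero.

PROPOSITION 2.3. *If $[Y_\ell(s)]_{k_1}\le2h(\ell/L)^{1/2}$ for all scales $\ell\le L$, then for all $N\ge1$,*

$$\mathbf P\{|W_L^s|_{1/4}>NhL^{-1/4}\}\le CN^{-k_1}.$$

## 3. Strategy of the proofs.

3.1. *Homogenization.* At each scale, the dynamic problem runs ahead of its boundary data, or behind them, with probability at least $1/2$. A limit of solutions is close to a polynomial, at all small scales, near almost every point. If the polynomial has the wrong velocity, many independent auxiliary problems must have the unlikely outcome, and there are too few polynomials for this to happen. The count is inspired by the treatment of straight runs in Aizenman and Burchard (1999). Proposition 2.1 then extends the information to all large scales.

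3.2. *Continuity.* We study the static problem at force $s_0$, in three steps.

1. If its fluctuations exceed $L^{1/2}$, we select scales at which they are neither negligible nor dominated by smaller scales.
2. At these scales the solution must dip below its boundary data on a macroscopic set, with probability bounded below. Otherwise the force could be lowered, contrary to (2.6).
3. Each dip delays a moving interface by a fixed fraction of the time needed to reach the next one. If the fluctuations are at most $L^{1/2}$, nearly flat stationary solutions do the same. Adding up the delays gives $V(s_0+)<V(s_0+)$, unless this number is zero.

## 4. Proof of the homogenization property.

4.1. *An alternative.* Call $(v,s)$ a *lower pair* if $X_L^-(v,s)/L^2\to0$ in probability along some sequence of scales tending to infinity. Define *upper pairs* in the same way with $X_L^+$.

LEMMA 4.1. *For all $v,s$ and $\delta>0$, either $(v-\delta,s+\delta)$ is a lower pair or $(v+\delta,s-\delta)$ is an upper pair.*

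PROOF. Call a scale $\ell$ *fast* if $\mathbf P\{w_\ell^{v,s}(\ell^2,0)\ge v\ell^2\}\ge1/2$. By a diagonal argument, choose scales $L_n\to\infty$ such that, for each $j$, $2^{-j}L_n$ is either fast for all large $n$ or not fast for all large $n$. Let $\mathcal J$ be the set of $j$ of the first kind. After a reflection if necessary, $\mathcal J$ has upper density at least $1/2$. We show that $(v-\delta,s+\delta)$ is then a lower pair along $(L_n)$.

*Step 1: one cube.* Let $P$ be a quadratic with $\Delta P\ge0$. Say that $z+Q_\ell$ *fails for $P$* if $w_\ell^{v,s}(\ell^2,0)<v\ell^2$ when this problem is posed on $z+Q_\ell$ in the medium shifted by

$$g=P+\frac\delta{2d}\Big(\frac{\ell^2}2-|x-z|^2\Big)-v\ell^2.$$

At a fast scale, this has probability at most $1/2$.

Suppose that a solution $u$ at force $s+\delta$ satisfies, for some $b\le v-\delta$,

$$|u-P-b(t-t_0)|<\frac{\delta\ell^2}{4d}\quad\text{on }[t_0-\ell^2,t_0]\times(z+\bar Q_\ell).\tag{4.1}$$

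Then $u-g$ is a supersolution at force $s$ in the shifted medium. It is at least $v(t-t_0+\ell^2)$ on the parabolic boundary, and less than $v\ell^2$ at $(t_0,z)$. Hence the cube fails for $P$.

*Step 2: counting.* We now use the units $L_n$ for space and $L_n^2$ for time and height. For infinitely many $J$, the set $\mathcal J\cap[J/4,J]$ has at least $J/5$ elements. We consider only these $J$. Given an integer $p$, extract a subset $\mathcal J_J$ with gaps at least $p+2$ and with at least $J/(5p+10)$ elements.

To a point $\xi$, attach the open cubes of half-side $2^{-j}$ centered at $\xi+i2^{1-j}e_1$, for $j\in\mathcal J_J$ and $1\le i\le2^p$. They are disjoint.

Let $\mathcal A_{n,J}$ be the event that all these cubes fail for $P$, for some $\xi\in2^{-J}\mathbb Z^d\cap[-1,1]^d$ and some quadratic $P$ with $\Delta P\ge0$ and coefficients in $2^{-3J}\mathbb Z\cap[-J,J]$. There are at most $2^{CJ}$ pairs $(\xi,P)$. Fix $p$ with $2^p/(5p+10)\ge C+1$. Then, for each $J$ and all large $n$,

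$$\mathbf P(\mathcal A_{n,J})\le2^{-J}.$$

*Step 3: conclusion.* Suppose that $X_{L_n}^-(v-\delta,s+\delta)>\eta L_n^2$ with probability at least $\eta>0$ along a subsequence. We can then choose $J_0$ and media $\omega_n$ in these events such that, for each $J\ge J_0$, $\omega_n\notin\mathcal A_{n,J}$ for all large $n$.

By (2.2) and (R1), a subsequence of the rescaled solutions converges uniformly to a continuous function $U$. By (2.1), fact (R2) applies to $U-(v-\delta)t$. So there is an interior point $(t_0,x_0)$ where $U$ has a Taylor polynomial $P_0(x)+b(t-t_0)$, with $\Delta P_0\ge0$ and $b\le v-\delta$.

For large $J$, round $(x_0,P_0)$ to a pair $(\xi,P)$ of Step 2, rounding the coefficients upward. On the cubes of half-side $2^{-j}$ attached to $\xi$, and for $t_0-4^{-j}\le t\le t_0$, we have $|U-P-b(t-t_0)|=o(4^{-j})$. Hence (4.1) holds for all of them when $J$, and then $n$, is large. Thus $\omega_n\in\mathcal A_{n,J}$, a contradiction. $\square$

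4.2. *The effective law.* Define

$$V(s)=\sup\{v:(v,s')\text{ is a lower pair for some }s'<s\}.$$

This function is nondecreasing and left-continuous. It is also finite. Indeed, $vt$ is a subsolution when $v$ is very negative. When $v-1\ge\Lambda(2d+s+K)_+$, comparison with $(v-1)t+|x|^2$ gives $X_L^-(v,s)\ge L^2$.

PROPOSITION 4.2. *Let $\eta>0$ and $k\ge1$. If $v<V(s-)$, then $\mathbf P\{X_L^-(v,s)>\eta L^2\}=O(L^{-k})$. If $v>V(s+)$, the same holds for $X_L^+(v,s)$.*

PROOF. The first claim follows from Proposition 2.1. For the second, choose $\delta\in(0,1)$ with $v-3\delta>V(s+4\delta)$. Then $(v-3\delta,s+3\delta)$ is not a lower pair. By Lemma 4.1, $(v-\delta,s+\delta)$ is an upper pair. Apply Proposition 2.1 after a reflection. $\square$

4.3. *Proof of points 1 and 2 of Theorem* (HP). We follow the scheme of Barles and Souganidis (1991).

*Comparison for the limit equation.* Let $u^1$ be a bounded upper semicontinuous subsolution and $u^2$ a bounded lower semicontinuous supersolution, with $u^1\le u^2$ on the parabolic boundary. If $u^1>u^2$ somewhere before time $T$, maximize

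$$u^1(t,x)-u^2(t,x')-\frac{|x-x'|^2}\sigma+\kappa|x|^2-\frac\kappa{T-t},$$

with $\kappa$, and then $\sigma$, small. Theorem 8.3 of Crandall, Ishii and Lions (1992) gives jets whose time derivatives and Hessians satisfy $b_1>b_2$ and $\operatorname{tr}M_1\le\operatorname{tr}M_2-2d\kappa$. For small $\sigma$,

$$b_1\le V\big((\operatorname{tr}M_1+F(t,x))+\big)\le V\big((\operatorname{tr}M_2+F(t,x'))-\big)\le b_2,$$

a contradiction.

*An event of full probability.* Apply Proposition 4.2 and the Borel–Cantelli lemma. Almost surely, for all rational $v,s$ with $v<V(s)$, we have $X_\ell^-(v,s)/\ell^2\to0$ uniformly over the cubes $z+Q_\ell$ with $|z|\le\ell^2$, and over the shifts by quadratics in $x-z$ with coefficients in $\ell^{-1}\mathbb Z\cap[-\ell^3,\ell^3]$. The same holds for $X_\ell^+$ when $v>V(s+)$. We work on this event.

*Passage to the limit.* By (2.1), the $u_\varepsilon$ are uniformly bounded on bounded time intervals. The usual barriers for (2.1) at the initial time and at exterior balls show that the half-relaxed limits $u_*\le u^*$ equal $G$ on the parabolic boundary.

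Let a smooth $\phi$ touch $u_*$ from below at an interior point $(t_0,x_0)$, and suppose that $\partial_t\phi<V(\Delta\phi+F)$ there. Choose rationals $v>\partial_t\phi$ and $s<\Delta\phi+F$ with $v<V(s)$. Let $P_0$ be the second-order Taylor polynomial of $\phi(t_0,\cdot)$, and set

$$P=P_0(x)-\kappa|x-x_0|^2+v(t-t_0).$$

For small $\kappa$, we have $\Delta P+F>s$ near $(t_0,x_0)$. For small $r$, we have $u_*\ge P+2cr^2$ on the parabolic boundary of every cylinder with top center $(t_0,x_0)$ and half-side in $[r,2r]$, where $c>0$.

Choose $(t_\varepsilon,x_\varepsilon)\to(t_0,x_0)$ realizing $u_*(t_0,x_0)$ along a subsequence, and a scale $\ell$ with $\varepsilon\ell\in[r,2r)$. Then $u_\varepsilon\ge P+cr^2$ on the parabolic boundary of the cylinder with top center $(t_\varepsilon,x_\varepsilon)$ and half-side $\varepsilon\ell$. Undo the scaling, round the polynomial, and compare with the dynamic problem. This gives

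$$u_\varepsilon(t_\varepsilon,x_\varepsilon)\ge P(t_0,x_0)+cr^2-o(1),$$

a contradiction.

Thus $u_*$ is a supersolution, and symmetrically $u^*$ is a subsolution. Comparison gives $u_*=u^*$, which proves points 1 and 2. $\square$

4.4. *Proof of point 3 of Theorem* (HP). We prove a local version, which is needed in Section 5.

LEMMA 4.3. *Fix $s$. There are constants $C_1,C_2$, and for each $\eta\in(0,1)$ a number $\delta\in(0,1)$, such that the following holds. Let $\tau\ge1$, and let $g$ be bounded and deterministic, with $s'+\Delta g\le s+\delta$. Every bounded solution of $(\mathrm E_{s'})$ on $[0,\tau]\times\mathbb Z^d$ with $u(0,\cdot)\le g$ satisfies $u\le g+C_1t$. Outside an exceptional event, it also satisfies*

$$u(t,0)\le g(0)+V(s+)t+\eta\tau,\qquad0\le t\le\tau.$$

*This event has probability $O(\tau^{-k})$ for every $k$, uniformly in $g$. It is defined from the restriction of $g$ to a cube $Q_\ell$ with $\ell=O(\sqrt\tau)$. It depends only on the columns $x\in Q_\ell$, at heights within $C_2\tau$ of $g(x)$.*

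PROOF. The first bound follows from the maximum principle. Let $v=V(s+)+\eta/2$, and choose $\delta$ with $V((s+2\delta)+)<v$. Let $\ell$ be the smallest scale with $\delta\ell^2\ge2d(C_1+|v|+1)\tau$, and put $g_1=g+\delta|x|^2/(2d)$.

In the medium shifted by $g_1$, the function $u-g_1$ is a subsolution at force $s+2\delta$. Up to time $\tau$, it is at most $vt$ on the parabolic boundary. Hence $u-g_1\le w:=w_\ell^{v,s+2\delta}$.

Take as exceptional event $\{w(t,0)>vt+\eta\tau/2\text{ for some }t\le\tau\}$, and apply Proposition 4.2. For $t\le\tau$, both $|w|$ and $g_1-g$ are at most $C\tau$ on $Q_\ell$, with $C$ independent of $\eta$. This gives $C_2$. $\square$

Point 3 follows by taking $g=0$ and $\tau\in\mathbb N$, and using the Borel–Cantelli lemma and the symmetric lower bound. It also shows that the reflected medium has effective law $-V(-\,\cdot)$, up to the values at jumps.

## 5. Proof of the continuity property.

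We assume $(\mathcal H.4)$ and prove that

$$V>0\text{ on }(s_0,\infty),\qquad V(s_0+)=0.\tag{5.1}$$

Theorem (CP) follows, with $F_c^+=s_0$, from (5.1), its reflected version and the monotonicity of $V$. When the force of a static problem is omitted, it is $s_0$.

5.1. *Upward fluctuations force downward ones.*

LEMMA 5.1. *Let $L=L_n\to\infty$ be scales and $h=h_n>0$. Assume that the interpolated functions $W_L(L\,\cdot)/h$ are tight in $C([-1,1]^d)$, and that $[Y_L^-]_{2k_0}=O(h)$. If $Y_{\theta L}^-/h\to0$ in probability for every $\theta=2^{-j}\le1$, then $Y_L^+/h\to0$ in probability.*

PROOF. Suppose not. We use $L$ as the unit of length and $h$ as the unit of height. By tightness, along a subsequence, there are $\kappa\in(0,1)$ and a fixed ball of radius $\kappa$ on which $W_L\ge\kappa$ with probability at least $\kappa$.

Let $R$ be a large power of two, and set

$$M=R^{d+4},\qquad\sigma=R^{-d-3},\qquad s=s_0-\sigma h/L^2.$$

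Write $W=W_{ML}^s$ and $Z=Y_{ML}^-(s)/h$.

*Step 1: reduction.* By interpolation, $[Y_L^-]_{k_0}=o(h)$. By (2.5), $[Y_{ML}^-]_{k_0}=o(h)$ for fixed $M$. By (2.4), $Z$ is stochastically dominated by $\sigma M^2+Y_{ML}^-/h$. Thus $\mathbf P\{Z>M^2\}\to0$, and

$$[Z]_{k_0}\le1+2\sigma M^2\,\mathbf P\{Z>1\}^{1/k_0}+o(1).$$

But (2.6) gives $[Z]_{k_0}\ge\sigma M^2/C$. We therefore obtain a contradiction once we prove

$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbf P\{1<Z\le M^2\}=0.\tag{5.2}$$

*Step 2: a raised ball near the minimum.* Consider the disjoint cubes of half-side $1$ centered in $2\mathbb Z^d$ and contained in the large cube. Consider also the levels $y\in(\kappa/4)\mathbb Z\cap[-M^2-1,0]$. Call a cube *good at level $y$* if its static solution at force $s$, with boundary value $y$, is at least $y+3\kappa/4$ on the translate of the fixed ball. By (2.4), this has probability at least $\kappa$ for large $R$.

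Outside an event of probability at most $CM^{d+2}(1-\kappa)^{cR}$, every point has, for every level, a good cube contained in its $R$-neighborhood. We discard this event, whose probability tends to 0 as $R\to\infty$.

Suppose that $W$ has a minimum $y_0\in[-M^2,-1]$ at $x_0$. Apply (2.3) with the level just below $y_0$. We get $W\ge y_0+\kappa/2$ on a ball $B(\zeta,\kappa)$ with $|\zeta-x_0|\le R$. The center $\zeta$ belongs to a deterministic set whose size does not depend on $n$.

*Step 3: a Hopf argument.* Set

$$\psi(x)=\frac\kappa4\min\Big\{1,\Big(\frac\kappa{2|x-\zeta|}\Big)^d\Big\}.$$

The minimum of $W-\psi$ is at most $y_0-\psi(x_0)$. It is therefore attained in $\{\kappa\le|x-\zeta|\le R\}$, and it lies at least $1/2$ below the boundary values. For large $R$ and $n$, we have $\Delta\psi\ge cR^{-d-2}\ge2\sigma$ within distance $\kappa/3$ of this annulus.

Fix $\theta=2^{-j}\le\kappa/(8d)$. In the original units, Lemma A.1 applies with $\ell=\theta L$ and $\eta=\sigma\theta^2h/C_0$. It bounds the probability of this situation by $C_R\,\mathbf P\{Y_{\theta L}^->\eta\}$, which tends to 0 as $n\to\infty$. This proves (5.2). $\square$

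5.2. *Motion above $s_0$.*

PROPOSITION 5.2. *$V(s)>0$ for all $s>s_0$.*

PROOF. The functions $W_L(L\,\cdot)/L^2$ are tight, by (R1) and the boundary barriers used for (2.2). Proposition 2.2 and Lemma 5.1, with $h=L^2$, give $Y_L/L^2\to0$ in probability.

Fix $\delta\in(0,1)$, and let $\rho$ be given by Proposition 2.1 with $R=1+|s_0|$. Put $\eta=\rho\ell^2/8$. For $-1\le i\le8/\rho$, let $W^i$ be the static solution on $Q_\ell$ with boundary value $i\eta$. Fix $\ell$ so large that $|W^i-i\eta|\le\eta$ for all these $i$, with probability at least $1-\rho/2$.

Now replace $a$ by $Aa$, with $A\ge1$. This changes neither the static problem nor $\rho$. Let $w=w_\ell^{1,s_0}$ in this accelerated medium. On the above event, $w\ge W^{-1}$ at all times.

The solution started from $W^{-1}$ with constant boundary value $i\eta$ increases to a stationary solution, which is at least $W^i$. Comparing with it from time $i\eta$ on, we get $w\ge W^i-o(1)$ for $t\ge(i+1)\eta$, as $A\to\infty$. Hence $w-t\ge-3\eta-o(1)$ on the whole cylinder.

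For large $A$, it follows that $\mathbf P\{X_\ell^-(1,s_0)>\rho\ell^2\}\le\rho$. By Proposition 2.1, the effective law of the accelerated medium is positive at $s_0+2\delta$. The acceleration is a change of time, so point 3 of Theorem (HP) gives $V((s_0+2\delta)+)>0$. Since $\delta$ is arbitrary, the claim follows. $\square$

5.3. *Selection of scales.*

LEMMA 5.3. *Either $[Y_L]_{k_1}=O(L^{1/2})$, or there are scales $L_n\to\infty$ and numbers $h_n\ge L_n^{1/2}$ such that*

$$\inf_n\mathbf P\{Y_{L_n}>h_n\}>0,\qquad[Y_\ell]_{k_1}\le2h_n(\ell/L_n)^{1/2}\quad\text{for all scales }\ell\le L_n.\tag{5.3}$$

PROOF. *Step 1: two independent slabs.* Let $h\ge1$ and let $P$ be affine. The slab between $P$ and $P+5h$ contains two slabs of thickness $2h$ at distance at least 1. Each contains a stationary supersolution on $Q_L$ with probability at least $\mathbf P\{Y_L\le h\}$. By $(\mathcal H.4)$, these events are independent. Thus

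$$\mathbf P\{\text{no stationary supersolution lies between }P\text{ and }P+5h\}\le\mathbf P\{Y_L>h\}^2.\tag{5.4}$$

In particular, $\mathbf P\{Y_L^+>5h\}\le\mathbf P\{Y_L>h\}^2$.

*Step 2: records.* Let $k\ge k_1$ and $\alpha\ge1/2$, and put $e_L=[Y_L]_k$. Suppose that $e_L/L^\alpha$ is unbounded. Call $L$ a *record* if $e_\ell/\ell^\alpha\le e_L/L^\alpha$ for all scales $\ell\le L$. At a record, choose $h$ such that

$$\mathbf P\{Y_L>h\}\ge\pi/2,\qquad\text{where }\pi=(e_L/h)^k.$$

Then $h\ge e_L/2$. All the required properties hold if $\pi$ is bounded below along infinitely many records. By Step 1,

$$\pi/2-C\pi^2\le\mathbf P\{Y_L^->h\}\le\pi.\tag{5.5}$$

Assume that $(\alpha-\gamma)k\ge2d+5$. Since $e_{L/m}\le m^{-\alpha}e_L$, inequality (2.5) gives

$$\mathbf P\{Y_L^->h\}\le C_m\pi^2+C^k\pi/m.$$

For a fixed large $m$, comparison with (5.5) bounds $\pi$ from below. With $\alpha=1/2$ and $k=k_1$, this proves the lemma for $d\ge2$.

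*Step 3: dimension one.* Take $k=k_1$ and $\alpha=1/2$, and fix a scale $m$ with $m^{1/2}\ge8\cdot16^k$. If $e_L/L^{1+1/(4k)}$ is unbounded, Step 2 applies with this exponent and with $28k$ in place of $k$. Otherwise, infinitely many records satisfy

$$e_{mL}\le m^{1+1/(2k)}e_L.\tag{5.6}$$

Indeed, if a record $L$ violates (5.6), the scale maximizing $e_\ell/\ell^{1/2}$ for $\ell\le mL$ is a record $L'>L$ with $e_{L'}\ge(L'/L)^{1+1/(2k)}e_L$. This cannot go on forever.

Take a large record satisfying (5.6). Consider the intervals $z+Q_L$, for $z\in2L\mathbb Z$ and $|z|\le mL/2$. By (5.5) and independence, with probability at least $m\pi/4-C_m\pi^2$, the static solution $w$ on one of them satisfies $w(x_0)<-h$ at some $x_0$.

By (5.4) and (5.6), outside an event of probability $C_m\pi^2$, there are for every $z$ stationary supersolutions $w_\pm$ on $Q_{mL}$ within $h/8$ of the lines

$$-\frac h2\pm\frac h{8L}(x-z).$$

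We have $w<w_\pm$ at $x_0$, and $w>w_\pm$ at $z-L$ and $z+L$. Glue, from left to right, the functions $w_-$, $\min(w,w_-)$, $\min(w,w_+)$ and $w_+$, with junctions at $z-L$, $x_0$ and $z+L$. The result is a stationary supersolution on $Q_{mL}$. It is less than $-h$ at $x_0$ and at least $mh/16-5h/8$ on the boundary. Hence

$$\frac{m\pi}4-C_m\pi^2\le\mathbf P\{Y_{mL}^->mh/16\}\le16^km^{1/2}\pi\le\frac{m\pi}8.$$

Again $\pi$ is bounded below. $\square$

5.4. *Local delays.* We argue by contradiction and assume from now on that $v:=V(s_0+)>0$.

LEMMA 5.4. *There are constants $\kappa\in(0,1)$ and $A$, and a sequence of parameters $(L,h,\tau,s)$, such that*

$$L\to\infty,\quad\kappa L^{1/2}\le h=o(L^2),\quad\tau/h\text{ is constant},\quad s=s_0+h/L^2.$$

*For each term there is an event $\mathcal D$, of probability at least $\kappa$ and depending only on the medium in $Q_{2L}\times[-Ah,Ah]$, on which the following holds. If a solution at force $s$ satisfies $u(0,\cdot)\le h$ on $Q_{2L}$ and $u\le v\tau+h$ on $[0,\tau]\times Q_{2L}$, then*

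$$u(\tau,x)\le v\tau-h\qquad\text{for }|x|_\infty\le\kappa L.$$

PROOF. *First case: (5.3) holds.* By Proposition 2.3, the functions $W_{\theta L_n}(\theta L_n\,\cdot)/h_n$ are tight for each $\theta=2^{-j}$. By (5.3) and Lemma 5.1, there is a $\theta$ for which $Y_{\theta L_n}^-/h_n$ does not tend to 0 in probability.

Put $L=\theta L_n$, pass to a subsequence, and let $h$ be a small fixed multiple of $h_n$. With probability bounded below, $W_L$ is bounded by a fixed multiple of $h$, and $W_L\le-3h$ on a deterministic subcube of half-side $\kappa L$. Since $Y_L^-/L^2\to0$, we have $h=o(L^2)$.

By (2.4), with the same probability there is a stationary supersolution $w$ at force $s$ such that $|w|\le A_1h$, $w\ge0$ on $\partial Q_L$, and $w\le-2h$ on the subcube. Set $\tau=A_1h/v$. Let $\mathcal D$ be this event, translated so that the subcube is centered at 0 and the heights are raised by $v\tau+h$. The raised supersolution is at least $h$ everywhere and at least $v\tau+h$ on the boundary of its cube. The conclusion follows by comparison.

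*Second case: $[Y_L]_{k_1}=O(L^{1/2})$.* Let $\tau=c_1L$ and $h=v\tau/6$, with $c_1$ small. Let $\mathcal D$ be the event that there is a stationary supersolution $w$ at force $s$ on $Q_L$ with values in $[h,4h]$. By (2.4), $\mathbf P(\mathcal D)\to1$. On $\mathcal D$,

$$\partial_t(u-w)\le a(x,u)\big[\Delta(u-w)+K|u-w|\big].$$

Let $n_j(t)$ be the maximum of $(u-w)_+$ over $\bar Q_{L-j}$. Then $n_0\le v\tau$ and $n_{j+1}(t)\le C\int_0^tn_j$. For small $c_1$ and large $L$,

$$n_{L/2}(\tau)\le v\tau\,\frac{(C\tau)^{L/2}}{(L/2)!}\le h.$$

Thus $u(\tau,\cdot)\le5h=v\tau-h$ on $Q_{L/2}$. $\square$

5.5. *Accumulation of the delays.* Let $u=u_s$ start from zero, with parameters far along the sequence of Lemma 5.4. We construct an upper bound for $u$ that moves at a speed less than $v$.

*Step 1: lag profiles.* Put $r=\lfloor\kappa L\rfloor$. Let $\varphi\ge0$ be smooth and supported in $(-1,1)^d$, with $\sum_{z\in\mathbb Z^d}\varphi(\cdot-z)=1$. For $N:\mathbb Z^d\to\mathbb Z$, set

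$$\Phi_N(x)=\theta h\sum_zN(z)\varphi(x/r-z).$$

Call $N$ a *profile* if it is bounded and 1-Lipschitz for $|\cdot|_\infty$. Fix $\theta\le1/4$ so small that $\theta h\le v\tau/2$ and that, for every profile,

$$|\Phi_N-\theta hN(z)|\le h/4\quad\text{on }rz+Q_{3L}.\tag{5.7}$$

We also have $|\Delta\Phi_N|\le Ch/L^2\to0$.

Let $\eta\in(0,1)$ satisfy $\eta\tau\le h/2$; its value is chosen at the end. Put $v'=v+\eta$. Let $\mathcal D(z,y)$ be the translate of $\mathcal D$ to the point $rz$ and the height $y$.

Apply Lemma 4.3, with $s_0$ in place of $s$, at each point of $rz+Q_{2L}$, to all $g=y-\Phi_N$ where $N$ is a profile with $N(z)=0$. Let $\mathcal F(z,y)$ be the union of the exceptional events. Only boundedly many restrictions of $N$ are involved, so

$$\mathbf P(\mathcal F(z,y))=:q=O(L^d\tau^{-k})\to0.$$

Both $\mathcal D(z,y)$ and $\mathcal F(z,y)$ depend only on the medium in

$$(rz+Q_{3L})\times[y-A'h,y+A'h],\tag{5.8}$$

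where $A'$ does not depend on $\eta$.

Fix an integer $N_*$ with $N_*\theta h\ge C_1\tau$. Define $\xi(z,y)=-N_*$ on $\mathcal F(z,y)$, $\xi(z,y)=1$ on $\mathcal D(z,y)\setminus\mathcal F(z,y)$, and $\xi(z,y)=0$ otherwise.

*Step 2: the upper bound.* Define profiles by $N_0=0$ and

$$y_j(z)=jv'\tau-\theta hN_j(z),\qquad\xi_j(z)=\xi(z,y_j(z)),$$

$$N_{j+1}(z)=\min_{z'}\big[N_j(z')+\xi_j(z')+|z-z'|_\infty\big].$$

We claim that

$$u(j\tau,\cdot)\le jv'\tau-\Phi_{N_j}.\tag{5.9}$$

Assume this for $j$. For $|x-rz|_\infty<r$, we then have

$$u((j+1)\tau,x)\le(j+1)v'\tau-\Phi_{N_j}(x)-\theta h\,\xi_j(z).\tag{5.10}$$

For $\xi_j(z)=-N_*$ and $\xi_j(z)=0$, this is given by the two bounds of Lemma 4.3. For $\xi_j(z)=1$, that lemma and (5.7) show that $u(j\tau+\cdot)-y_j(z)$ satisfies the hypotheses of Lemma 5.4. Hence $u((j+1)\tau,x)\le y_j(z)+v\tau-h$, which implies (5.10) by (5.7).

Multiply (5.10) by $\varphi(x/r-z)$ and sum over $z$. Since $N_{j+1}\le N_j+\xi_j$, this gives (5.9) for $j+1$.

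*Step 3: linear growth of the lag.* Fix $J$. Following minimizers backward from $z_J=0$, we get points $z_j$ and values $\xi_j=\xi_j(z_j)$ such that

$$N_j(z_j)=\sum_{i<j}\big(\xi_i+|z_{i+1}-z_i|_\infty\big).$$

The sequence $(z_j,\xi_j)$ therefore determines the heights $y_j(z_j)$.

We have $y_{j+1}(z)-y_j(z)\ge v\tau/2$, and each $N_j$ is 1-Lipschitz. So there is an integer $b$, independent of $\eta$ and $L$, with the following property. For any sequence that can occur, two regions (5.8) whose indices differ by at least $b$ either have no common column or lie at vertical distance at least 1.

By $(\mathcal H.2)$ and $(\mathcal H.4)$, the regions in one residue class modulo $b$ are independent. Taking the geometric mean over the classes, we bound the probability of a prescribed sequence by $\prod_j\pi(\xi_j)^{1/b}$, where $\pi(1)=1$, $\pi(0)=1-\kappa$ and $\pi(-N_*)=q$. Thus, for $\mu>0$,

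$$\mathbf Ee^{-\mu N_J(0)}\le\Big[\big(e^{-\mu}+(1-\kappa)^{1/b}+e^{\mu N_*}q^{1/b}\big)\sum_{z\in\mathbb Z^d}e^{-\mu|z|_\infty}\Big]^J.$$

Fix $\mu$ large. There is $c_2>0$, independent of $\eta$ and $L$, such that the bracket is at most $e^{-2\mu c_2}$ whenever $q$ is small enough. Then, almost surely, $N_J(0)\ge c_2J$ for all large $J$.

*Step 4: conclusion.* Choose $\eta<c_2\theta h/\tau$, and then $L$ so large that Steps 1–3 apply. By (5.9), almost surely,

$$\limsup_{J\to\infty}\frac{u_s(J\tau,0)}{J\tau}\le v+\eta-\frac{c_2\theta h}\tau<v.$$

Since $s>s_0$, we have $V(s-)\ge v$. This contradicts point 3 of Theorem (HP). Together with Proposition 5.2, it proves (5.1) and Theorem (CP). $\square$

## APPENDIX A: PROOFS OF PROPOSITIONS 2.1 AND 2.2

We show that a large deviation requires two separated bad cubes, or one very bad cube. Recursions of this kind are classical in percolation; Bodineau and Teixeira (2015) use multiscale arguments for interfaces.

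Fix a smooth $\chi:\mathbb R^d\to[0,1]$, equal to 1 for $|x|_\infty\le1/2$ and to 0 for $|x|_\infty\ge1$. Fix $C_0\ge6$ such that $3|\Delta[\chi(\cdot/\ell)]|\le C_0\ell^{-2}$ for all scales $\ell$.

LEMMA A.1. *Let $\ell<L$ be scales, let $z\in\ell\mathbb Z^d$ with $|z|_\infty\le L$, and let $0<\eta\le H$. Let $\psi$ be deterministic, with*

$$s'+\Delta\psi\ge s+C_0\eta\ell^{-2}\quad\text{on }Q_L\cap(z+Q_{2\ell}).$$

*There is an event, depending only on the columns in $z+Q_{2\ell}$ and of probability at most $7(H/\eta)\mathbf P\{Y_\ell^-(s)>\eta\}$, which occurs whenever the minimum of $W_L^{s'}-\psi$ has these three properties:*

- *it lies in $[-H,H]$;*
- *it is at least $3\eta$ below all boundary values;*
- *it is attained at a point $x_0$ with $|x_0-z|_\infty\le\ell/2$.*

*The same holds for $w_L^{v',s'}-v't-\psi$, with $X_\ell^-(v,s)$ in place of $Y_\ell^-(s)$, provided $v'\le v-C_0\eta\ell^{-2}$ and $(|v|+|v'|)L^2\le H$.*

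PROOF. Let $B=z'+Q_\ell$, where $z'$ is the nearest point to $z$ with $|z'|_\infty\le L-\ell$. Then $x_0\in B\subset Q_L\cap(z+Q_{2\ell})$. The function $\chi_z=\chi((\cdot-z)/\ell)$ vanishes on $\partial B\setminus\partial Q_L$ and equals 1 at $x_0$.

For integers $|j|\le3H/\eta$, set $g_j=\psi+3\eta\chi_z+j\eta$. Then $s'+\Delta g_j\ge s$ in $B$. The event is that $Y_\ell^-(s)>\eta$ (respectively, $X_\ell^-(v,s)>\eta$) on $B$, in the medium shifted by one of the $g_j$. Denote the minimum by $y_0$.

In the static case, choose $j$ with $j\eta\le y_0<(j+1)\eta$. Then $W_L^{s'}-g_j$ is nonnegative on $\partial B$ and less than $-2\eta$ at $x_0$. So the event occurs.

In the dynamic case, let $t_0$ be the time of the minimum, and put $t_1=(t_0-\ell^2)_+$. Choose $j$ with $j\eta\le y_0+v't_0-v(t_0-t_1)<(j+1)\eta$. For $t_1\le t\le t_0$,

$$w_L^{v',s'}\ge\psi+j\eta+v(t-t_1)+C_0\eta(t_0-t)\ell^{-2},$$

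with an additional $3\eta$ on the parabolic boundary of the large cylinder. Hence $w_L^{v',s'}-g_j-v(t-t_1)$ is nonnegative on the parabolic boundary of $(t_1,t_0]\times B$. It is less than $-2\eta$ at $(t_0,x_0)$, and we conclude by comparison. $\square$

PROOF OF PROPOSITION 2.1. Let $L=m\ell$ with $m\ge2$. Let $\theta\le1$, $v'\le v-C_0\theta$ and $s'\ge s+C_0\theta$. We first show that

$$\mathbf P\{X_L^-(v',s')>Cm\ell^2\}\le Cm^{2d+4}\theta^{-2}\,\mathbf P\{X_\ell^-(v,s)>\theta\ell^2\}^2,\tag{A.1}$$

where $C\ge2$ depends only on $d,\lambda,K$ and on a bound for the velocities and forces.

Comparison with $v't+C(|x|^2-dL^2)$ allows us to take $H=CL^2$ in Lemma A.1. Take $\eta=\theta\ell^2$. On the event in (A.1), the choice $\psi=0$ shows that the event of the lemma occurs at some center $z_1$.

Next take the convex function $\psi=C'\ell(\ell^2+|x-z_1|^2)^{1/2}$. Choose $C'$ so that $\lambda(\Delta\psi+s'-K)>|v'|$ on $z_1+Q_{6\ell}$. If $C$ is large, the minimum of $w_L^{v',s'}-v't-\psi$ is at least $3\eta$ below the boundary values. It cannot be attained in $z_1+Q_{6\ell}$, because at a minimum $\partial_tw\le v'$ and $\Delta w\ge\Delta\psi$. So the event of the lemma occurs, for this $\psi$, at a center $z_2$ with $|z_2-z_1|_\infty\ge4\ell$.

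For fixed $(z_1,z_2)$ the two events are independent. Summing over these pairs gives (A.1).

Now put $\theta_j=2^{-j-1}\delta/C_0$, and let $m_j$ be the scale in $[C/\theta_{j+1},2C/\theta_{j+1})$. Starting from $(\ell,v,s)$, set

$$\ell_{j+1}=m_j\ell_j,\qquad v_{j+1}=v_j-C_0\theta_j,\qquad s_{j+1}=s_j+C_0\theta_j.$$

The numbers $\rho_j=\mathbf P\{X_{\ell_j}^-(v_j,s_j)>\theta_j\ell_j^2\}$ satisfy $\rho_{j+1}\le B^{j+1}\rho_j^2$ for a constant $B\ge1$. With $\rho=\min(\theta_0,B^{-2}/2)$, induction gives $\rho_j\le B^{-j-2}2^{-2^j}$, whereas $\log\ell_j=O(j^2)$.

For $\ell_{j+1}\le L<\ell_{j+2}$, apply (A.1) once more, from $(\ell_j,v_j,s_j)$ to $(L,v',s')$. The threshold is $o(L^2)$, and the probability is $O(L^{-k})$ for all $k$. $\square$

PROOF OF PROPOSITION 2.2. Let $L=m\ell$. There is a subharmonic function $\Psi$ on $\mathbb Z^d$ with $\Delta\Psi\ge c\ell^{-2}$ on $Q_{6\ell}$ and $0\le\Psi\le Cm^\gamma$ for $|x|_\infty\le2L$. For $d=1$, take $(1+x^2/\ell^2)^{1/2}$. For $d\ge2$, average the potential kernel of $\mathbb Z^2$, in the first two coordinates, over a square of half-side $6\ell$, and subtract a constant. Its oscillation is $O(\log m)$.

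Let $\delta\ge0$ and $h\ge\delta\ell^2$, and suppose that $h<Y_L^-(s+\delta)\le2h$. Set

$$\psi^0=\frac{h|x|^2}{8dL^2},\qquad\psi^z=\psi^0+c'hm^{-\gamma}\Psi(\cdot-z),$$

with $c'$ so small that these functions take values in $[0,h/4]$. Put $H=3h$ and

$$\eta_1=\frac1{C_0}\Big(\delta\ell^2+\frac h{4m^2}\Big),\qquad\eta_2=c''hm^{-\gamma},$$

with $c''$ small. Both numbers are at most $h/4$.

The event of Lemma A.1 for $(\psi^0,\eta_1)$ occurs at some center $z_1$. Let $z_2$ be a center nearest to a minimum point of $W_L^{s+\delta}-\psi^{z_1}$. If $|z_2-z_1|_\infty\ge4\ell$, the event for $(\psi^{z_1},\eta_1)$ occurs at $z_2$, and it is independent of the first. Otherwise, the event for $(\psi^{z_1},\eta_2)$ occurs there. Hence

$$\mathbf P\{h<Y_L^-(s+\delta)\le2h\}\le Cm^{2d+4}\big[\mathbf P\{Y_\ell^-(s)>\eta_1\}^2+\mathbf P\{Y_\ell^-(s)>\eta_2\}\big].\tag{A.2}$$

Taking $\delta=0$ and summing over $h,2h,4h,\ldots$ gives (2.5).

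Next let $e>[Y_\ell^-(s)]_{k_0}$ and $\delta=me/\ell^2$. Bound the two factors of the square in (A.2) using the two terms of $\eta_1$. The bracket is then at most $C(me/h)^{k_0}$. For all scales $m$ larger than some $m_0=m_0(d)$, we obtain

$$[Y_{m\ell}^-(s+me/\ell^2)]_{k_0}\le Cm^{3/2}e\le m^2e/2.$$

Iterate, with a first ratio in $[m_0,m_0^2)$ and all later ratios equal to $m_0$. This reaches every large scale. The quantity $e/\ell^2$ is halved at each step, and the total increase of the force is at most $2m_0^2e/\ell^2$. This proves (2.6).

Finally, $Y_L^-(s)=0$ for $s\ge K$, and $Y_L^-(s)\ge cL^2$ for $s<-K$. So $s_0$ is finite. The infimum is attained by (2.4). $\square$

## APPENDIX B: PROOF OF PROPOSITION 2.3

The following lemma is proved by blow-up, in the manner of Simon (1997).

LEMMA B.1. *There is $R=R(d)$ with the following property. Let $W$ vanish outside $Q_L$, with $0<M\le|W|_{1/4}\le2M$. Then there are a scale $\ell\le L$, a cube $B=z+Q_\ell\subset Q_L$ with $z\in\ell\mathbb Z^d$, a harmonic quadratic $P$ with $|P|\le RML^{1/4}$ on $\bar B$, and a sign, such that*

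$$\pm(W-P)\le0\text{ on }\partial B,\qquad\max_B\,\pm(W-P)\ge M\ell^{1/4}/R.$$

PROOF. Otherwise, take counterexamples with $M=1$ and $R\to\infty$. Extend each one to $\mathbb Z^d$ by odd reflections across the faces, which at most doubles the seminorm. Choose $x,x'$ attaining $|W|_{1/4}$, and a scale $r\le L$ with $r\le|x-x'|_\infty\le2r$.

Along a subsequence, $r^{-1/4}(W(x+r\,\cdot)-W(x))$ converges locally uniformly to a nonconstant $1/4$-Hölder function $U$. It is defined on $\mathbb R^d$ if $r\to\infty$, and on a lattice if $r$ is constant. We show that $U$ is harmonic, which contradicts Liouville's theorem.

On the limiting reflection hyperplanes, the mean value property holds by oddness. Consider a point $x_0$ off these hyperplanes.

In the lattice case, any values at the $2d$ neighbors of a point are matched by a harmonic quadratic. If $\Delta U(x_0)\ne0$, the conclusion of the lemma would therefore hold with $\ell=1$ for large $R$.

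In the continuous case, suppose that a quadratic with negative Laplacian touches $U$ from above at $x_0$. Write it as $P-c|\cdot-x_0|^2$, with $P$ harmonic and $c>0$. Then $U-P$ has a strict local maximum at $x_0$. The conclusion of the lemma would hold for large $R$, with $\ell$ a small fixed multiple of $r$. The same argument applies from below, so $U$ is harmonic near $x_0$. $\square$

PROOF OF PROPOSITION 2.3. Let $M=2^iNhL^{-1/4}$ with $i\ge0$, and suppose that $M\le|W_L^s|_{1/4}\le2M$. Apply Lemma B.1.

Round $P$ in the appropriate direction, with error at most $M\ell^{1/4}/(3R)$ on $\bar B$. The rounded harmonic quadratic can be taken in a deterministic family of size at most $C(L/\ell)^{(d+1)^2}$. By (2.3), the static problem on $B$ in the correspondingly shifted medium satisfies $Y_\ell(s)>M\ell^{1/4}/(2R)$. Each such event has probability at most $C(2^iN)^{-k_1}(\ell/L)^{k_1/4}$.

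There are at most $C(L/\ell)^d$ cubes, and $k_1/4>d+(d+1)^2$. Summing over cubes, quadratics, scales $\ell$ and integers $i$ gives the result. $\square$
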